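\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\wt}{\operatorname{wt}}
\newcommand{\width}{\operatorname{width}}
\newcommand{\mon}{\operatorname{mon}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\GL}{\operatorname{GL}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}
\title[Standard monomials for invariants of matrices and quivers]{Gr\"obner bases and standard monomials for invariants of matrices and quivers}
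\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give an explicit monomial basis, in every characteristic, for the ring of invariants of any finite quiver with any dimension vector. This includes the ring of invariants of several $n\times n$ matrices under simultaneous conjugation. We prove that the relations of Razmyslov, Procesi and Zubkov form a Gr\"obner basis with square-free initial ideal. For framed acyclic quivers the Gr\"obner basis consists of minors, and the case of two vertices is the theorem of Fieldsteel and Klein on Li's double determinantal varieties.
\end{abstract}

\section{Introduction}

Li's double determinantal varieties arose among Nakajima's graded quiver varieties. They are cut out by minors of the horizontal and the vertical concatenation of a list of generic matrices. Fieldsteel and Klein \cite{FK} used liaison to prove Li's conjecture that these minors are a Gr\"obner basis and define a normal Cohen--Macaulay variety. A special case is in \cite{CDS}, and Illian and Li \cite{IL} extended the Gr\"obner basis theorem to all bipartite quivers.

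The coordinate rings of these varieties, like classical determinantal rings, are rings of invariants of framed quivers. One may therefore ask for a Gr\"obner basis and a standard monomial theory for the invariants of an arbitrary quiver. For the quiver with one vertex and several loops this is a classical problem: describe a basis of the ring of invariants of several $n\times n$ matrices.

Generators and relations for these rings have long been known. The generators are the coefficients $\sigma_k(w)$ of the characteristic polynomials of products of the matrices, and the relations say that $\sigma_k$ vanishes on linear combinations of such products when $k>n$. This is due to Procesi \cite{Pro76} and Razmyslov \cite{Raz74} in characteristic zero, and to Donkin \cite{Don92} and Zubkov \cite{Zub96} in general. For quivers see \cite{LP90,Don94,Zub01}. These theorems do not say which monomials in the generators are linearly independent. Gr\"obner bases are known for $2\times2$ matrices \cite{DD01}, and the ring has been computed in a few other small cases, such as two $3\times3$ matrices \cite{Ter86}. In multilinear degree, the permutations with no decreasing subsequence of length $n+1$ index a basis \cite{BR01,Pro21}. In characteristic zero there are bases defined by representation theory \cite{PR13}, which do not consist of monomials. To our knowledge, no monomial basis or Gr\"obner basis has been found for general $n$.

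Our rule is as follows. Let $w$ be a cyclic word in the matrices that is not a proper power. Cut the periodic word $\cdots www\cdots$ between two letters. Reading away from the cut gives two infinite words, its \emph{past} and its \emph{future}. Two cuts, of the same word or of different words, \emph{cross} if one has the lexicographically smaller past and the larger future. Given a monomial in the $\sigma_k(w)$, count each cut of $w$ with multiplicity the largest $k$ for which $\sigma_k(w)$ occurs. The monomial is \emph{standard} if it has at most $n$ pairwise crossing cuts. For a general quiver one imposes this condition at each vertex.

\begin{maintheorem}
Let $Q$ be a finite quiver with a dimension vector, over an algebraically closed field of any characteristic.
\begin{enumerate}
\item The standard monomials form a basis of the ring of invariants of $Q$.
\item The Razmyslov--Procesi--Zubkov relations form a Gr\"obner basis of the ideal of all relations, under any term order compatible with the weight of Definition \ref{def:weight}. The initial ideal is square-free.
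\item For a framed acyclic quiver, the minors of the path matrices form a Gr\"obner basis under any antidiagonal term order. They generate a prime ideal with normal Cohen--Macaulay quotient.
\end{enumerate}
\end{maintheorem}

Part (3) covers double and bipartite determinantal ideals, one-sided mixed ladder determinantal ideals, and the ideals of tensor trains of every order. Parts (1) and (2) give a straightening algorithm over $\mathbb Z$, a basis for the trace algebra of generic matrices, and a new proof of Zubkov's theorem. When $Q$ has oriented cycles there are infinitely many variables, and the Gr\"obner basis is infinite. We do not impose Nakajima's moment map equations, and the Cohen--Macaulay property in (3) is deduced from known theorems of invariant theory.

Several ideas are borrowed. Counting standard monomials by the Robinson--Schensted correspondence goes back to Sturmfels \cite{Stu90}. Sorting the cuts of a multiset of cyclic words is the idea behind the Gessel--Reutenauer bijection \cite{GR93} and the extended Burrows--Wheeler transform \cite{MRRS}; here they are sorted in both directions at once. To locate initial terms we use a sub-action, in the sense of ergodic optimization \cite{Jen19}.

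Section \ref{sec:prelim} contains the definitions. Section \ref{sec:special} opens with a counting lemma and then proves part (3), where the initial terms are easy to see. Section \ref{sec:general} proves parts (1) and (2), works an example, and gives a dimension formula.

\section{Preliminaries}\label{sec:prelim}

Let $K$ be an algebraically closed field. Let $Q$ be a quiver with finitely many vertices and $N$ arrows, with loops and multiple arrows allowed, and fix an integer $n_x\geq0$ for each vertex $x$. To an arrow $a\colon x\to y$ attach a generic $n_x\times n_y$ matrix $M_a$. Paths are read from left to right, and $M_u=M_{a_1}\cdots M_{a_l}$ for $u=a_1\cdots a_l$. The group $G=\prod_x\GL_{n_x}$ acts by $M_a\mapsto g_xM_ag_y^{-1}$. Let $R$ be its ring of invariants in the polynomial ring on the entries of the $M_a$. It is graded by $\mathbb N^N$, with one degree for each arrow.

Closed paths have positive length. A closed path is \emph{primitive} if it is not a proper power, and a \emph{cycle} is a primitive closed path up to rotation. Let
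\[
S=K[\sigma_k(w)\mid w\text{ a cycle},\ k\geq1]
\]
be a polynomial ring, define $\varphi\colon S\to R$ by $\varphi(\sigma_k(w))=\tr\bigwedge^kM_w$, and put $J=\ker\varphi$. We grade $S$ so that $\varphi$ preserves degrees. Each graded piece of $S$ is finite dimensional. Donkin's theorem \cite{Don92,Don94} says that $\varphi$ is surjective.

Suppose a closed path $z$ is a rotation of $w^j$, where $w$ is a cycle. Regard the $\sigma_k(w)$ as the elementary symmetric functions of auxiliary variables $y_1,y_2,\dots$, and set
\[
\delta_z(t)=\prod_i(1-ty_i^j)\in S[[t]].
\]
The coefficient of $t^e$ is an integer polynomial in the $\sigma_k(w)$, and it equals $(-1)^e\sigma_e(w)$ if $j=1$. We have $\varphi(\delta_z(t))=\det(1-tM_z)$.

\begin{definition}\label{def:natural}
Let $U$ be a finite set of closed paths at $x$, regarded as an alphabet, and let $t_u$, $u\in U$, be commuting variables. For a cyclic word $z=u_1\cdots u_r$ in this alphabet, let $\bar z$ be the concatenated closed path and let $t^z=t_{u_1}\cdots t_{u_r}$. Define $F_{U,\mathbf k}\in S$ by
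\begin{equation}\label{eq:amitsur}
\prod_z\delta_{\bar z}(t^z)=\sum_{\mathbf k\in\mathbb N^U}F_{U,\mathbf k}\,t^{\mathbf k},
\end{equation}
where $z$ runs over the primitive cyclic words in the alphabet $U$. The \emph{natural generators} are the $F_{U,\mathbf k}$ with $|\mathbf k|>n_x$.
\end{definition}

Amitsur's formula \cite{Ami80} says that $\varphi$ sends \eqref{eq:amitsur} to $\det(1-\sum_ut_uM_u)$. This polynomial has degree at most $n_x$ in the $t_u$, so the natural generators lie in $J$. They are the Razmyslov--Procesi--Zubkov relations. We will not assume that they generate $J$.

Choose any two bijections $\iota$ and $\omega$ from the set of arrows to $\{1,3,\dots,2N-1\}$. They will order pasts and futures respectively. Put $\epsilon=1/(2N+1)$. For a path $u=a_1\cdots a_l$ and $X,Y\in[0,1]$, define
\[
\xi(u)=\sum_{i=1}^l\epsilon^{l+1-i}\iota(a_i),\qquad \eta(u)=\sum_{i=1}^l\epsilon^i\omega(a_i),
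\]
\[
X\cdot u=\xi(u)+\epsilon^lX,\qquad u\cdot Y=\eta(u)+\epsilon^lY.
\]
These operations are compatible with concatenation. As $a$ runs over the arrows, the intervals $[0,1]\cdot a$ are disjoint and lie in $(0,1)$, and the same holds for the intervals $a\cdot[0,1]$.

A \emph{cut} at $x$ is a primitive closed path $z$ based at $x$, pictured as $\cdots zz\,|\,zz\cdots$. A cycle of length $l$ has $l$ cuts. We identify a cut $s$ with the point $(X_s,Y_s)$ of the unit square determined by $X_s\cdot z=X_s$ and $z\cdot Y_s=Y_s$. Then $X_s$ orders pasts lexicographically by $\iota$, and $Y_s$ orders futures lexicographically by $\omega$. In particular, distinct cuts differ in both coordinates.

The future of $s$ begins with a path $u$ if and only if $Y_s\in u\cdot[0,1]$, and its past ends with $u$ if and only if $X_s\in[0,1]\cdot u$. Moving the cut across $u$ is a bijection
\[
T_u\colon(X,\,u\cdot Y)\longmapsto(X\cdot u,\,Y)
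\]
from the cuts of the first kind to those of the second. It preserves the order of each coordinate and the underlying cycle.

For two cuts at the same vertex, write $s<s'$ if $X_s<X_{s'}$ and $Y_s<Y_{s'}$. Say that $s$ is \emph{northwest} of $s'$, and $s'$ is \emph{southeast} of $s$, if $X_s<X_{s'}$ and $Y_s>Y_{s'}$. In that case the two cuts \emph{cross}. An \emph{antichain} is a set of pairwise crossing cuts.

\begin{definition}\label{def:standard}
Let $m$ be a monomial of $S$. For a cycle $w$, let $h(w)$ be the largest $k$ such that $\sigma_k(w)$ divides $m$, or $0$ if there is none. Put $h(s)=h(w)$ for each cut $s$ of $w$, and $h(A)=\sum_{s\in A}h(s)$. Let $\width_x(m)$ be the maximum of $h(A)$ over all antichains $A$ of cuts at $x$. The monomial $m$ is \emph{standard} if $\width_x(m)\leq n_x$ for all $x$.
\end{definition}

The nonstandard monomials span an ideal generated by square-free monomials.

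\begin{definition}\label{def:weight}
For a path $u=a_1\cdots a_l$, put
\[
\kappa(u)=\sum_{1\leq i<j\leq l}\epsilon^{j-i+1}\iota(a_i)\omega(a_j).
\]
For a closed path $z=a_1\cdots a_l$, extend the indices periodically and put
\[
\wt(z)=\sum_{j=1}^l\ \sum_{i=-\infty}^{j-1}\epsilon^{j-i+1}\iota(a_i)\omega(a_j).
\]
Give $\sigma_k(w)$ the \emph{weight} $k\wt(w)$. A term order on $S$ is \emph{compatible with weight} if, among monomials of the same degree, those of smaller weight are larger.
\end{definition}

Such orders exist: compare total degrees, then weights, and break ties lexicographically. The number $\wt(z)$ is invariant under rotation, and $\wt(z^j)=j\wt(z)$. Hence the coefficient of $t^e$ in $\delta_z(t)$ is homogeneous of weight $e\wt(z)$. Splitting the sums in Definition \ref{def:weight} gives
\begin{align}
\kappa(uv)&=\kappa(u)+\kappa(v)+\xi(u)\eta(v),\label{eq:kappa}\\
\wt(u_1\cdots u_r)&=\sum_{i=1}^r\bigl(\kappa(u_i)+X_i\,\eta(u_i)\bigr).\label{eq:wt}
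\end{align}
In \eqref{eq:wt} the path $u_1\cdots u_r$ is closed, and the $X_i\in[0,1]$ are determined by $X_{i+1}=X_i\cdot u_i$, with indices modulo $r$.

Finally, we recall the Robinson--Schensted correspondence. Write permutations as words, and let $P(\pi)$ and $P^*(\pi)=P(\pi^{-1})$ be the insertion and recording tableaux of $\pi$. Two words are Knuth equivalent if they have the same insertion tableau. The \emph{pattern} of a word with distinct letters is the permutation with the same relative order. We use the following facts from \cite[Chapters 2--5]{Ful97} and \cite{Hai92}.
\begin{enumerate}
\item[(RS1)] The number of rows of $P(\pi)$ is the length of a longest decreasing subsequence of $\pi$.
\item[(RS2)] The insertion tableau of the subword of $\pi$ formed by an interval of values depends only on $P(\pi)$ and the interval.
\item[(RS3)] Whether an elementary Knuth move applies to three given adjacent positions of $\pi$, and the recording tableau of the result, depend only on $P^*(\pi)$.
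\item[(RS4)] A tableau of shape $\lambda$ is the product of tableaux of shapes $\mu_1,\dots,\mu_r$ in exactly $c^\lambda_{\mu_1,\dots,\mu_r}$ ways. Here $c^\lambda_{\mu_1,\dots,\mu_r}$ is the coefficient of the Schur function $s_\lambda$ in $s_{\mu_1}\cdots s_{\mu_r}$.
\end{enumerate}

Divide the positions into $r$ consecutive blocks. Call two recording tableaux of shape $\lambda$ \emph{equivalent} if, when paired with the same insertion tableau, they give words whose factors in each block are Knuth equivalent. By (RS3), this does not depend on the insertion tableau. The shapes $\mu_1,\dots,\mu_r$ of the factors form the \emph{type} of the class; by (RS2), applied to inverses, they depend only on the recording tableau. By (RS4) there are $c^\lambda_{\mu_1,\dots,\mu_r}$ classes of this type. Passing to inverses, a division of the values into blocks defines classes of insertion tableaux in the same way.

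\section{The special case of acyclic quivers}\label{sec:special}

We begin with a lemma that holds for every quiver. It reduces each of our Gr\"obner basis statements to finding enough initial terms.

For a degree $\alpha=(\alpha_a)$, put
\begin{equation}\label{eq:dim}
d(\alpha)=\sum_{(\mu_a)}\ \prod_x\ \sum_{\lambda}c^\lambda_{(\mu_a)_{a\text{ out of }x}}\;c^\lambda_{(\mu_a)_{a\text{ into }x}},
\end{equation}
where $\mu_a$ runs over the partitions of $\alpha_a$, and $\lambda$ runs over the partitions with at most $n_x$ rows.

\begin{lemma}\label{lem:count}
There are at most $d(\alpha)$ standard monomials of degree $\alpha$, and $d(\alpha)\leq\dim_KR_\alpha$.
\end{lemma}

\begin{proof}
In characteristic zero, Cauchy's formula for each arrow and Schur's lemma at each vertex give $\dim R_\alpha=d(\alpha)$. In general $R_\alpha$ is the kernel of the coaction minus the trivial coaction. This linear map is defined over $\mathbb Z$, so the dimension of its kernel can only increase in positive characteristic.

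For the first assertion we may assume that, at each vertex $x$, the sum of the $\alpha_a$ over incoming arrows equals the sum over outgoing arrows; otherwise $S_\alpha=0$. Consider families $\pi=(\pi_x)$ in which $\pi_x$ is a permutation of that many letters. Divide the positions of $\pi_x$ into consecutive blocks of sizes $\alpha_a$, one for each arrow into $x$, in the order given by $\iota$. Divide its values in the same way according to the arrows out of $x$, in the order given by $\omega$. For $a\colon x\to y$, let $\pi_x|_a$ be the subword of $\pi_x$ with values in block $a$, and let $\pi_y^a$ be the factor of $\pi_y$ with positions in block $a$. Call $\pi$ \emph{coherent} if $\pi_x|_a$ and $\pi_y^a$ have the same pattern for every $a$.

\emph{From coherent families to monomials.} View each $\pi_x$ as a set of points (position, value). For coherent $\pi$, matching the points of $\pi_x|_a$ with those of $\pi_y^a$ defines a permutation $T$ of all the points. Each step of $T$ is labeled by an arrow, and the steps with a given label preserve the order of both coordinates. Following $T$ forwards and backwards gives each point a future and a past. These are periodic and determine each other.

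Call the set of points with a given future a \emph{cluster}. If the value of a point lies between the values of two points of a cluster, then all three take the same step, and their images are in the same order. Repeating this shows that the values of a cluster form an interval. Likewise its positions form an interval. The map $T$ carries clusters to clusters and preserves their patterns. Thus all clusters belonging to a cycle $w$ have the same pattern $\tau_w$. Put
\[
\mon(\pi)=\prod_w\prod_i\sigma_{\rho_{w,i}}(w),
\]
where $\rho_{w,1}\geq\rho_{w,2}\geq\cdots$ are the column lengths of $P(\tau_w)$.

\emph{From monomials to coherent families.} Given $m\in S_\alpha$, choose for each cycle $w$ a permutation $\tau_w$ whose column lengths are the indices $k$ of the factors $\sigma_k(w)$ of $m$, with multiplicity. Replace every cut of $w$ by a very small copy of the graph of $\tau_w$. The resulting points at $x$ have the pattern of a permutation $\pi_x$. The maps $T_a$ show that $\pi$ is coherent and that $\mon(\pi)=m$. By (RS1), the longest decreasing subsequences of $\tau_w$ have length $h(w)$. Hence $P(\pi_x)$ has exactly $\width_x(m)$ rows.

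\emph{The invariant.} To a coherent $\pi$ attach, for every $x$, the class of $P(\pi_x)$ for the value blocks and the class of $P^*(\pi_x)$ for the position blocks. For $a\colon x\to y$, the types of $P(\pi_x)$ and $P^*(\pi_y)$ have the same entry $\mu_a$ at $a$, by coherence. So there are at most $d(\alpha)$ such invariants in which the shape at each $x$ has at most $n_x$ rows. It remains to show that coherent families $\pi$ and $\pi'$ with the same invariant have the same monomial.

Define a third family $\pi''$ by
\[
P(\pi''_x)=P(\pi_x),\qquad P^*(\pi''_x)=P^*(\pi'_x).
\]
The words $\pi''_y$ and $\pi_y$ have the same insertion tableau and equivalent recording tableaux, so $(\pi''_y)^a$ and $\pi_y^a$ are Knuth equivalent. By (RS2), so are $\pi''_x|_a$ and $\pi_x|_a$. Since $\pi$ is coherent, the patterns of $\pi''_x|_a$ and $(\pi''_y)^a$ have the same insertion tableau. The same argument for the inverse permutations, with $\pi'$ in place of $\pi$, shows that they have the same recording tableau. Therefore $\pi''$ is coherent.

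Now label points by their values. The map $T$ sends the $i$th value of block $a$ at $x$ to the $i$th smallest letter of the factor in block $a$ at $y$. This factor has the same letters for $\pi''$ as for $\pi$. So the two families assign the same future to each value, and their clusters occupy the same intervals of values. By (RS2), corresponding clusters have the same shape. Thus $\mon(\pi'')=\mon(\pi)$. Labeling points by positions and using pasts gives $\mon(\pi'')=\mon(\pi')$ in the same way.
\end{proof}

\begin{definition}
A quiver is \emph{framed acyclic} if it has a vertex $\infty$ with $n_\infty=1$ whose removal leaves no oriented cycle. A \emph{route} is a closed path at $\infty$ that does not visit $\infty$ in between. Let $Z$ be the polynomial ring with one variable $z_p$ for each route $p$.

For $x\neq\infty$, the \emph{path matrix} $H_x=(z_{uv})$ has a row for each path $u$ from $\infty$ to $x$ and a column for each path $v$ from $x$ to $\infty$, neither visiting $\infty$ in between. Rows are in increasing order of $\xi(u)$ and columns in increasing order of $\eta(v)$. These are the lexicographic orders obtained by reading away from $x$. A term order on $Z$ is \emph{antidiagonal} if the leading term of every minor of every $H_x$ is its antidiagonal term.
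\end{definition}

The arrows out of and into $\infty$ are the framing vectors and covectors. A route visits $x$ at most once, so the entries of $H_x$ are distinct variables. Antidiagonal orders exist. Indeed, give $z_p$ the weight $\kappa(p)$. By \eqref{eq:kappa} and the rearrangement inequality, the antidiagonal term is the unique term of least weight in each minor.

\begin{theorem}\label{thm:acyclic}
Let $Q$ be framed acyclic. The map $Z\to R$ given by $z_p\mapsto M_p$ is surjective. Under any antidiagonal term order, the $(n_x+1)$-minors of the matrices $H_x$, for $x\neq\infty$, form a Gr\"obner basis of its kernel.
\end{theorem}

\begin{proof}
Every cycle passes through $\infty$, where its matrix has size $1\times1$ and is a product of routes. Surjectivity therefore follows from Donkin's theorem. The image of $H_x$ is the product of a matrix with $n_x$ columns and one with $n_x$ rows, so the minors lie in the kernel. Call a monomial of $Z$ \emph{reduced} if it is divisible by none of their antidiagonal terms. The reduced monomials span $R$, and we must show that they are independent. By Lemma \ref{lem:count}, it suffices to give a degree-preserving injection from reduced monomials to standard monomials.

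Write a reduced monomial as $z_{p_1}\cdots z_{p_r}$ with $\eta(p_1)\leq\dots\leq\eta(p_r)$. Let $\theta(i)$ be the rank of $p_i$ when the list is sorted by $\xi$, with equal routes kept in their order. Each orbit of $\theta$ gives a closed path $p_ip_{\theta(i)}p_{\theta^2(i)}\cdots$. Write it as $w^j$ with $w$ a cycle, and let $m$ be the product of the $\sigma_1(w)^j$ over all orbits. The routes can be recovered from $m$, so this assignment is injective.

If $i<i'$, then either $\eta(p_i)<\eta(p_{i'})$, or $p_i=p_{i'}$ and $\theta(i)<\theta(i')$. Hence the future $p_ip_{\theta(i)}\cdots$ increases weakly with $i$. So does the past $\cdots p_{\theta^{-2}(i)}p_{\theta^{-1}(i)}$, for the same reason. Thus no two cuts of $m$ at $\infty$ cross.

A cut of $m$ at $x\neq\infty$ divides one of the routes into a row $u$ and a column $v$ of $H_x$. Two crossing cuts have different rows, since otherwise $T_u^{-1}$ would carry them to crossing cuts at $\infty$. Similarly they have different columns. An antichain of $n_x+1$ cuts would therefore give an antidiagonal term dividing $z_{p_1}\cdots z_{p_r}$. So $m$ is standard.
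\end{proof}

\begin{corollary}\label{cor:CM}
The minors in Theorem \ref{thm:acyclic} generate a prime ideal whose quotient is normal and Cohen--Macaulay. The quotient by its antidiagonal initial ideal is reduced and Cohen--Macaulay.
\end{corollary}

\begin{proof}
The quotient is $R$, which is a normal domain because it is the ring of invariants of one. In characteristic zero it is Cohen--Macaulay by \cite{HR74}. In positive characteristic the coordinate ring of a space of quiver representations has a good filtration \cite{Don94}, and Hashimoto's theorem \cite{Has01} then shows that $R$ is strongly $F$-regular, hence Cohen--Macaulay. Passing to a square-free initial ideal preserves depth \cite{CV20}.
\end{proof}

\begin{example}
Below we describe the quiver with $\infty$ removed. Reversing $\omega$ turns antidiagonals into diagonals.
\begin{enumerate}
\item Take parallel arrows from $x$ to $y$, framing vectors at $x$, and framing covectors at $y$. Then $H_x$ and $H_y$ are the horizontal and vertical concatenations of a list of generic matrices. We recover the Gr\"obner basis theorem of \cite{FK} for every diagonal order. A bipartite quiver framed in the same way gives that of \cite{IL}.
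\item Take $x_1\to\dots\to x_d$ with framing vectors and covectors at every vertex. The $H_{x_i}$ are rectangles whose union is a one-sided ladder, and we obtain the mixed ladder determinantal ideals of \cite{GM00,Gor07} for such ladders.
\item Take parallel arrows from $x_i$ to $x_{i+1}$ for $1\leq i<d-1$, framing vectors at $x_1$, and framing covectors at $x_{d-1}$. The routes index the entries of a tensor of order $d$, and $H_{x_i}$ is the flattening that separates the first $i$ indices from the rest. Thus these minors are a Gr\"obner basis for the ideal of tensor trains \cite{Ose11} of any given ranks.
\end{enumerate}
\end{example}

\section{The general case}\label{sec:general}

\begin{theorem}\label{thm:general}
For every $Q$, the standard monomials form a basis of $R$. Under any term order compatible with weight, the natural generators form a Gr\"obner basis of $J$, and the initial ideal is spanned by the nonstandard monomials.
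\end{theorem}

We outline the argument first. Given a nonstandard monomial, we sever its cycles along a large antichain and call the resulting set of paths $U$. The terms of a suitable $F_{U,\mathbf k}$ are the ways of gluing these paths back together, and we want the original gluing to have the least weight. A cycle may pass through the antichain several times, so the rearrangement inequality no longer applies. We will choose the antichain as far northeast as possible. The curve through it then gives a lower bound for the weight of every gluing, which only the original one attains.

\begin{proposition}\label{prop:initial}
Let $m$ be a monomial with $\width_x(m)>0$. There are a finite set $U$ of closed paths at $x$ and a vector $\mathbf k\in\mathbb N^U$ with $|\mathbf k|=\width_x(m)$ such that $F_{U,\mathbf k}$ has a unique term of least weight. Up to sign, this term is a square-free monomial dividing $m$.
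\end{proposition}

\begin{proof}
Let $\Sigma$ be the finite set of cuts at $x$ with $h(s)>0$. Among the antichains $A\subseteq\Sigma$ with $h(A)=\width_x(m)$, choose one for which
\[
\{s\in\Sigma\mid s\leq a\text{ for some }a\in A\}
\]
is maximal under inclusion. We list the points of $A$ from northwest to southeast. Let $\gamma\colon[0,1]\to[0,1]$ be the decreasing piecewise linear function whose graph joins $(0,1)$, the points of $A$, and $(1,0)$. For $s\in\Sigma$ put
\[
e(s)=Y_s-\gamma(X_s).
\]
No point of $\Sigma$ can be added to $A$, so each is comparable to a point of $A$. Therefore $e(s)=0$ exactly when $s\in A$. Moreover, $e(s)>0$ exactly when $s>a$ for some $a\in A$, and $e(s)<0$ exactly when $s<a$ for some $a\in A$.

For a closed path $u$ at $x$, let $\Sigma_u$ be the set of points of $\Sigma$ whose future begins with $u$, and let $\Sigma^u=T_u\Sigma_u$. Thus $\Sigma_u$ is the part of $\Sigma$ in a horizontal strip, and $\Sigma^u$ is the part in a vertical strip. Put
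\[
B_u=A\cap\Sigma_u,\qquad C_u=T_u^{-1}(A\cap\Sigma^u),\qquad A_u=B_u\cap C_u.
\]
Both $B_u$ and $C_u$ are antichains.

\begin{claim}\label{cl:sides}
Let $r\in A_u$ and $s\in B_u\cup C_u$. If $s$ is northwest of $r$, then $e(s)\leq0\leq e(T_us)$. If $s$ is southeast of $r$, then $e(s)\geq0\geq e(T_us)$.
\end{claim}

Write $T=T_u$. Let $B$ and $C$ be the parts of $B_u$ and $C_u$ that lie northwest of $r$. We make two observations about a point $a\in A$.
\begin{enumerate}
\item[(i)] If $a<c$ with $c\in C$, then $a\in B$. Indeed, $X_a<X_c<X_r$, so $a$ is northwest of $r$. Then $Y_r<Y_a<Y_c$, so $a$ lies in the horizontal strip.
\item[(ii)] If $a>Tb$ with $b\in B$, then $a\in TC$. Indeed, $Y_a>Y_{Tb}>Y_{Tr}$, so $a$ is northwest of $Tr$. Then $X_{Tb}<X_a<X_{Tr}$, so $a$ lies in the vertical strip.
\end{enumerate}
Suppose the first assertion of the claim fails. Then either $e(c)>0$ for some $c\in C$, or $e(Tb)<0$ for some $b\in B$. By (i) or (ii), there is a pair $b<c$ with $b\in B$ and $c\in C$. Let $B'\subseteq B$ and $C'\subseteq C$ be the sets of points that occur in such pairs. Then $C'$ and $TB'$ are disjoint from $A$. Put
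\[
A_1=(A\setminus B')\cup C',\qquad A_2=(A\setminus TC')\cup TB'.
\]
A point of $A$ cannot be greater than a point of $C'$, since it would then be greater than a point of $B'$. If it is less than a point of $C'$, it lies in $B'$ by (i). Hence $A_1$ is an antichain. Likewise, a point of $A$ cannot be less than a point of $TB'$, and if it is greater than one, it lies in $TC'$ by (ii). Hence $A_2$ is an antichain.

Since $T$ preserves $h$, we have $h(A_1)+h(A_2)=2h(A)$. Neither summand exceeds $h(A)$, so $h(A_1)=h(A)$. But the set of points weakly below $A_1$ strictly contains the set of points weakly below $A$. This contradicts the choice of $A$ and proves the first assertion.

Interchanging the two coordinates preserves the order $<$, exchanges northwest with southeast, and exchanges the horizontal strip with the vertical one. The same argument applied to $T^{-1}$ therefore proves the second assertion.

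\begin{claim}\label{cl:crossing}
Suppose $A_u\neq\emptyset$, and let $I_u$ be the smallest closed interval containing the $X_a$ with $a\in A_u$. The function
\[
D_u(X)=u\cdot\gamma(X\cdot u)-\gamma(X)\qquad(0\leq X\leq1)
\]
is negative to the left of $I_u$, zero on $I_u$, and positive to the right of $I_u$. Each of $A_u$ and $T_uA_u$ consists of consecutive points of $A$.
\end{claim}

The function $D_u$ is continuous, and it is linear between the points $0$, $1$, and $X_s$ for $s\in A\cup C_u$. Since $u\cdot[0,1]\subseteq(0,1)$, we have $D_u(0)<0<D_u(1)$. Fix $r\in A_u$.

A point $s\in A\setminus\Sigma_u$ lies above the horizontal strip if it is northwest of $r$, and below the strip otherwise. So $D_u(X_s)$ is negative in the first case and positive in the second. For $s\in B_u\cup C_u$ and $u$ of length $l$, we have
\[
D_u(X_s)=e(s)-\epsilon^l\,e(T_us).
\]
At least one of the two terms vanishes, and both vanish exactly when $s\in A_u$. If $s\neq r$, then $s$ crosses $r$. Claim \ref{cl:sides} gives $D_u(X_s)\leq0$ when $X_s<X_r$, and $D_u(X_s)\geq0$ when $X_s>X_r$.

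Taking for $r$ the first and then the last point of $A_u$ gives the stated signs. It also shows that every $s\in A\cup C_u$ with $X_s\in I_u$ belongs to $A_u$. Applied to $s\in A$ and to $s\in C_u$, this proves the last sentence of the claim.

\medskip

We now sever the cycles along $A$. Starting from $a\in A$, move the cut forward along its cycle until it first returns to $A$. Let $u(a)$ be the path traversed and $\theta(a)$ the point reached. Then $\theta$ is a permutation of $A$. Put $U=\{u(a)\mid a\in A\}$.

\begin{claim}\label{cl:return}
For $u\in U$ we have $A_u=\{a\in A\mid u(a)=u\}$.
\end{claim}

The right side is clearly contained in the left. Suppose $b\in A_u$ and $u(b)=u'\neq u$. Then $u=u'u''$ for a closed path $u''$, and we have $b\in A_{u'}$ and $T_{u'}b\in A_{u''}$. Choose $r\in A$ with $u(r)=u$, so that $s=T_{u'}r$ is not in $A$. We have $r\in B_{u'}$ and $s\in C_{u''}$.

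If $r$ is southeast of $b$, then $s$ is southeast of $T_{u'}b$. Claim \ref{cl:sides} for $u'$ gives $e(s)\leq0$, and Claim \ref{cl:sides} for $u''$ gives $e(s)\geq0$. If $r$ is northwest of $b$, both inequalities are reversed. In either case $s\in A$, a contradiction. This proves the claim.

\medskip

Thus the sets $A_u$, $u\in U$, partition $A$ into \emph{blocks} of consecutive points, and the intervals $I_u$ are disjoint. The sets $\theta(A_u)$ also partition $A$ into runs of consecutive points, and $\theta$ preserves order on each block. Since distinct cuts have distinct futures,
\begin{equation}\label{eq:separate}
\text{if } a\neq a',\text{ then }\theta^j(a)\text{ and }\theta^j(a')\text{ lie in different blocks for some }j\geq0.
\end{equation}

Let $w_1,\dots,w_q$ be the cycles that have a cut in $A$. They correspond to the orbits of $\theta$. The $j$th orbit spells a cyclic word $z_j$ in the alphabet $U$ with $\bar z_j=w_j$. The words $z_j$ are distinct and primitive because the $w_j$ are.

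\begin{claim}\label{cl:bound}
There are real numbers $c_u$, $u\in U$, such that every primitive cyclic word $z=u_1\cdots u_r$ in the alphabet $U$ satisfies
\[
\wt(\bar z)\geq c_{u_1}+\dots+c_{u_r},
\]
with equality if and only if $z$ is one of $z_1,\dots,z_q$.
\end{claim}

Put $\Phi(X)=\int_0^X\gamma$ and
\[
g_u(X)=\kappa(u)+X\eta(u)+\Phi(X\cdot u)-\Phi(X).
\]
The derivative of $g_u$ is $D_u$. By Claim \ref{cl:crossing}, $g_u$ attains its minimum $c_u$ on $[0,1]$ precisely on $I_u$. The terms involving $\Phi$ cancel around a closed path, so \eqref{eq:wt} gives
\[
\wt(\bar z)=\sum_{i=1}^rg_{u_i}(X_i),\qquad X_{i+1}=X_i\cdot u_i.
\]
This proves the inequality, with equality exactly when $X_i\in I_{u_i}$ for all $i$. That condition holds for each $z_j$.

Conversely, assume the condition holds for $z$. Suppose $X_1$ lies strictly between $X_a$ and $X_{a'}$ for consecutive points $a,a'$ of $A_{u_1}$. Then $X_2$ lies strictly between the first coordinates of $\theta(a)$ and $\theta(a')$, which are consecutive in $A$. Since $X_2\in I_{u_2}$, both points belong to $A_{u_2}$. Continuing indefinitely contradicts \eqref{eq:separate}. So $X_1=X_a$ for some $a\in A_{u_1}$. It follows that $X_{i+1}$ is the first coordinate of $\theta^i(a)$ and that $u_{i+1}=u(\theta^i(a))$. Hence $z$ is a power of some $z_j$. As $z$ is primitive, $z=z_j$, and the claim is proved.

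\medskip

Define $k_u=h(A_u)$, so that $|\mathbf k|=\width_x(m)$. By \eqref{eq:amitsur}, $F_{U,\mathbf k}$ is a sum over all choices of exponents $f_z\geq0$ with $\prod_z(t^z)^{f_z}=t^{\mathbf k}$. The corresponding summand is the product of the coefficients of $t^{f_z}$ in the series $\delta_{\bar z}(t)$, and it has weight $\sum_zf_z\wt(\bar z)$. By Claim \ref{cl:bound}, this weight is at least $\sum_uk_uc_u$, with equality exactly when $f$ is supported on $z_1,\dots,z_q$. One such choice is $f_{z_j}=h(w_j)$. We show that it is the only one.

Given such a choice, put $\beta(a)=f_{z_j}-h(w_j)$ for $a$ in the $j$th orbit of $\theta$. Then $\beta$ is $\theta$-invariant and has sum zero on each $A_u$, hence also on each $\theta(A_u)$. Let $E(a)$ be the sum of $\beta$ over the points of $A$ up to and including $a$. For $a\in A_u$, the number $E(a)$ is the partial sum within $A_u$, and $E(\theta(a))$ is the corresponding partial sum within $\theta(A_u)$. So $E$ is $\theta$-invariant, and it vanishes at the last point of each block.

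Every orbit of $\theta$ contains the last point of some block. Otherwise a point of that orbit and its successor in $A$ would remain adjacent in a common block under all powers of $\theta$, contrary to \eqref{eq:separate}. Hence $E=0$ and $\beta=0$.

The unique term of least weight in $F_{U,\mathbf k}$ is therefore $\pm\prod_{j=1}^q\sigma_{h(w_j)}(w_j)$. This monomial is square-free and divides $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $J'\subseteq J$ be the ideal of the natural generators. By Proposition \ref{prop:initial}, every nonstandard monomial is congruent modulo $J'$ to an integer combination of monomials of the same degree and strictly greater weight. There are finitely many monomials in each degree, so the standard monomials span $S/J'$. This ring surjects onto $R$ by Donkin's theorem. Lemma \ref{lem:count} now shows that $J'=J$ and that the standard monomials are a basis of $R$.

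Under a term order compatible with weight, every nonstandard monomial is divisible by the leading term of a natural generator. The initial ideal of $J$ can contain no further monomial, because it has the same Hilbert function as $J$.
\end{proof}

Together with Theorem \ref{thm:acyclic} and Corollary \ref{cor:CM}, this proves the Main Theorem.

\begin{example}
Take two loops $a$ and $b$, with $a$ before $b$ in both orders. There are eight monomials of degree $(3,3)$ that involve no $\sigma_k(a)$ or $\sigma_k(b)$. The table lists their cuts in order of pasts, recording the rank of each future.
\[
\begin{array}{l|c|c}
\text{monomial}&\text{pattern of cuts}&\text{width}\\\hline
\sigma_1(ab)^3,\ \ \sigma_1(ab)\sigma_2(ab),\ \ \sigma_3(ab)&21&2,\ 4,\ 6\\
\sigma_1(a^2b)\,\sigma_1(ab^2)&426153&3\\
\sigma_1(a^2bab^2)&562341&3\\
\sigma_1(a^2b^2ab)&634512&3\\
\sigma_1(a^3b^3)&632541&4\\
\sigma_1(ab)\,\sigma_1(a^2b^2)&653421&5
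\end{array}
\]
Four of them are standard for $n=3$, in agreement with Teranishi's description of the invariants of two $3\times3$ matrices \cite{Ter86}.

The last monomial has two antichains of size five, $65321$ and $65421$. The proof of Proposition \ref{prop:initial} selects the second. Its return paths are $b,b,b,a,a^2$, so $U=\{b,a,a^2\}$ and $\mathbf k=(3,1,1)$. The resulting relation, valid for $n\leq4$, is
\[
\sum_{l+i+j=3}(-1)^l\sigma_l(b)\bigl(\tr(b^ia)\tr(b^ja^2)-\tr(b^iab^ja^2)\bigr)=0,
\]
where $\sigma_0=1$. Its term of least weight is $\tr(ab)\tr(a^2b^2)$.
\end{example}

\subsection{A dimension formula and further consequences}

\begin{corollary}
In every characteristic, $\dim_KR_\alpha=d(\alpha)$ is the number of standard monomials of degree $\alpha$. The standard monomials are also a $\mathbb Z$-basis of the ring generated over $\mathbb Z$ by the polynomials $\tr\bigwedge^kM_w$.
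\end{corollary}

\begin{proof}
By Theorem \ref{thm:general}, both inequalities in Lemma \ref{lem:count} are equalities. The rewriting in the proof of that theorem has integer coefficients, so the standard monomials span over $\mathbb Z$. They are independent over $\mathbb Z$ because they are independent over $\mathbb C$.
\end{proof}

The \emph{trace algebra} of $d$ generic $n\times n$ matrices is the algebra of $\GL_n$-equivariant polynomial maps from $d$-tuples of matrices to matrices. To describe it, adjoin to the quiver with $d$ loops at $x$ a vertex $\infty$ with $n_\infty=1$ and two arrows $b\colon\infty\to x$ and $c\colon x\to\infty$.

\begin{corollary}
The trace algebra has a basis consisting of the elements $\varphi(m)M_u$ for which $\sigma_1(buc)\,m$ is standard. Here $u$ is a possibly empty word in the loops, and $m$ is a monomial in the $\sigma_k(w)$ with $w$ a cycle in the loops.
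\end{corollary}

\begin{proof}
The map $F\mapsto M_bFM_c$ identifies the trace algebra with the space of invariants of the enlarged quiver that have degree one in each of $b$ and $c$. The monomials of these degrees are exactly the $\sigma_1(buc)\,m$, and Theorem \ref{thm:general} applies.
\end{proof}

\end{document}
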